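\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thmL}{Theorem}
\renewcommand{\thethmL}{\Alph{thmL}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{questions}{Questions}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bP}{\mathbb{P}}

\title{On the Severi inequality in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G17, 14J40, 14K12, 14C17}
\keywords{Severi inequality, maximal Albanese dimension, positive characteristic, Chern numbers}

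\begin{document}

\begin{abstract}
We study the Severi inequality $\vol(K_X)\geq 2\,n!\,\chi(X,\omega_X)$ for smooth projective $n$-folds of maximal Albanese dimension in characteristic $p>0$. We prove it for threefolds, and for weakly ordinary varieties of any dimension. In general it fails for every $n\geq 6$ and every $p$, and for every $n\geq 4$ if $p=2$. We also determine all linear inequalities between the Chern numbers of smooth $n$-folds in an abelian variety of dimension greater than $2n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

The Severi inequality states that a smooth projective complex $n$-fold $X$ of maximal Albanese dimension satisfies
\begin{equation}\label{severi}
\vol(K_X)\geq 2\,n!\,\chi(X,\omega_X). \tag{$*$}
\end{equation}
It was proven by Pardini for surfaces \cite{Par05}, and by Barja and Zhang in higher dimension \cite{Bar15,Zha14}. Smooth double covers of abelian varieties give equality.

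In positive characteristic, Yuan and Zhang established \eqref{severi} for surfaces \cite{YZ14}, and surfaces on or near the line of equality were studied in \cite{GSZ19,Con21}. To our knowledge, the problem has remained open in every dimension $n\geq 3$. Our first result gives two cases in which the inequality survives.

\begin{thmL}[Theorem \ref{main_positive}]\label{A}
Let $X$ be a smooth projective $n$-fold of maximal Albanese dimension in characteristic $p>0$. If $n\leq 3$, or if $X$ is weakly ordinary, then
\[ \vol(K_X)\geq 2\,n!\,\chi(X,\omega_X). \]
\end{thmL}

Here \emph{weakly ordinary} means that Frobenius acts bijectively on every $H^i(X,\cO_X)$. We do not ask the Albanese morphism to be separable. Without one of the two hypotheses, the inequality is false.

\begin{thmL}[Theorem \ref{main_negative}]\label{B}
Assume that $n\geq 6$, or that $n\geq 4$ and $p=2$. Over every algebraically closed field of characteristic $p$, there is a smooth projective $n$-fold $X$ of general type and of maximal Albanese dimension such that
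\[ \vol(K_X)\leq \min\left\{\tfrac43\, n!,\ 2n^3\pi^n\right\}\cdot\chi(X,\omega_X). \]
\end{thmL}

In characteristic $2$, the Severi inequality therefore holds in dimension $n$ if and only if $n\leq 3$. In every characteristic, the factor $n!$ is lost altogether as $n$ grows.

The varieties of Theorem \ref{B} are obtained by resolving singularities, so one may wonder whether \eqref{severi} holds when $K_X$ is ample, or when $X$ is embedded in an abelian variety. For such an embedded variety, $\Omega_X$ is globally generated, so its Schur numbers are non-negative (cf.\ \cite{FL83}). We show that there is no other linear constraint.

\begin{thmL}[Theorem \ref{main_chern}]\label{C}
Let $A$ be an abelian variety of dimension greater than $2n$ in characteristic $p>0$.
\begin{enumerate}
\item A real linear combination of Chern numbers of $\Omega_X$ is non-negative for all smooth $n$-folds $X\subseteq A$ if and only if it is a non-negative combination of Schur polynomials.
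\item If $n\geq 14$ and $n\equiv 2 \pmod 4$, then $A$ contains a smooth $n$-fold with ample canonical bundle which violates \eqref{severi}.
\end{enumerate}
\end{thmL}

Over the complex numbers, the Miyaoka--Yau inequality rules out the first statement as soon as $n\geq2$. For earlier work on Chern numbers in positive characteristic, see \cite{Szp79,CU15} for surfaces and \cite{DS17} in higher dimension.

Our results do not decide the following cases.

\begin{questions}
\begin{enumerate}
\item Does \eqref{severi} hold for all fourfolds and fivefolds of maximal Albanese dimension when $p$ is odd?
\item What is the smallest dimension of a counterexample with $K_X$ ample?
\end{enumerate}
\end{questions}

\subsection{Strategy of proofs}

Let $g=\dim\Alb(X)$, and let $X_d\to X$ be the \'etale cover induced by multiplication by $d$ on $\Alb(X)$. The use of these covers is due to Pardini. Zhang's proof over the complex numbers consists of the two inequalities
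\begin{equation}\label{two_steps}
\chi(X,\omega_X)\ \leq\ \limsup_{d}\frac{p_g(X_d)}{d^{2g}}\ \leq\ \frac{\vol(K_X)}{2\,n!}.
\end{equation}

\subsubsection{The inequality}
The right half of \eqref{two_steps} is a higher-dimensional form of Clifford's theorem. Zhang remarks in \cite[Section 3]{Zha14} that his induction also applies in positive characteristic. Since an inseparable Albanese morphism produces non-reduced hyperplane sections, we give a complete proof over function fields. It follows the methods of \cite{Xia87,Zha14,Che15}.

The left half comes from the generic vanishing theorem \cite{GL87}, which is false in positive characteristic \cite{HK15}. For threefolds, we replace it by the lower bound $h^1(\cO)-h^2(\cO)$ for the dimension of the Picard scheme. For weakly ordinary varieties, we use Baudin's subsheaf of the direct image of $\omega_X$, which has the same semistable Euler characteristic as $\omega_X$ \cite{Bau25}. We bound this number by the generic rank of a Fourier--Mukai transform.

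\subsubsection{The counterexamples}
In characteristic $2$, we divide a blow-up of a supersingular abelian variety by a foliation of rank one.

In odd characteristic, we pull back a family of curves by a high power of the Frobenius of its base, as Szpiro did for surfaces \cite{Szp79}. The Euler characteristic is then governed by the top Chern character of the Hodge bundle, and Mumford's formula expresses it through a Bernoulli number. The factorial growth of these numbers is what defeats \eqref{severi}.

For Theorem \ref{C}, we take complete intersections in the quotient by a varying infinitesimal group. This combines ideas of Godeaux--Serre \cite{Ser58} and Moret-Bailly \cite{MB81}. The quotient adds the Frobenius pullback of a chosen vector bundle to the class of the cotangent bundle, and we arrange for this term to dominate.

\subsection{Notations}

\begin{itemize}
\item Unless stated otherwise, varieties are integral and defined over an algebraically closed field $k$ of characteristic $p>0$. We write $F$ for the absolute Frobenius, and $q=p^e$ for a power of $p$.
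\item A morphism is called generically finite if it is so onto its image. A smooth projective variety has \emph{maximal Albanese dimension} if it has a generically finite morphism to an abelian variety.
\item On an $n$-fold $X$, we set $\vol(D)=\limsup_j n!\,h^0(jD)/j^n$ and $p_g(X)=h^0(X,\omega_X)$.
\item The Bernoulli numbers are defined by $z/(1-e^{-z})=\sum b_mz^m/m!$. We have $b_6=1/42$, $b_{10}=5/66$ and $b_{14}=7/6$. For $m\geq6$ with $m\equiv2\pmod 4$, they increase with $m$ and satisfy $b_m>2\,m!/(2\pi)^m$.
\end{itemize}

\section{Preliminaries}

\subsection{Semistable Euler characteristics}

A \emph{Cartier module} on a projective variety $Y$ is a coherent sheaf $\cM$ with a map $F_*\cM\to\cM$. This map induces a semilinear operator on each $H^i(Y,\cM)$. We denote by $\chi_{ss}(Y,\cM)$ the alternating sum of the dimensions of the stable images of these operators. The canonical sheaf of a smooth variety is a Cartier module via the Cartier operator.

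\begin{thm}[{\cite[Sections 3 and 5]{Bau25}}]\label{baudin_GR}
Let $X$ be a smooth projective variety whose Albanese morphism $a\colon X\to A$ is generically finite.
\begin{enumerate}
\item There is a Cartier submodule $\mathcal G\subseteq a_*\omega_X$ with $\chi_{ss}(A,\mathcal G)=\chi_{ss}(X,\omega_X)$.
\item If $X$ is weakly ordinary, then $A$ is ordinary and $\chi_{ss}(X,\omega_X)=\chi(X,\omega_X)$.
\end{enumerate}
\end{thm}

Let $R=k[[x_1,\dots,x_g]]$, and let $V$ be the automorphism of $R$ which fixes each $x_i$ and takes $p$-th roots of coefficients. A \emph{$V$-module} is a finitely generated $R$-module $N$ with a linear map $N\to V^*N$. Set
\[ \chi_{ss}(N)=\sum_i(-1)^i\dim_k\varinjlim_e\Tor^R_i(V^{e*}N,k). \]
This number is additive in short exact sequences. The next statement rests on the generic vanishing theory of \cite{HP16}.

\begin{thm}[{\cite[Section 4]{Bau25}}]\label{baudin_V}
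\leavevmode
\begin{enumerate}
\item If a $V$-module $N$ is killed by a power of some $x_i$, then $\chi_{ss}(N)=0$.
\item Let $\cM$ be a Cartier module on an ordinary abelian variety $A$ of dimension $g$. Let $\mathcal N$ be the degree zero cohomology sheaf of the Fourier--Mukai transform of $R\mathcal Hom(\cM,\omega_A[g])$. Then the completed local ring of $\hat A$ at $0$ can be identified with $R$, in such a way that the completed stalk $N$ of $\mathcal N$ is a $V$-module with $\chi_{ss}(N)=\chi_{ss}(A,\cM)$.
\end{enumerate}
\end{thm}

By Serre duality and generic base change, the rank of $\mathcal N$ equals $h^0(A,\cM\otimes P)$ for general $P\in\Pic^0(A)$.

\subsection{Families of curves and toroidal singularities}

The following consequence of Grothendieck--Riemann--Roch holds in any characteristic.

\begin{thm}[Mumford's formula, \cite{Mum83}; see \cite{FP00} for pointed curves]\label{mumford}
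Let $m\geq2$ be even, and let $B$ be a smooth projective variety of dimension $m-1$. Let $f\colon Y\to B$ underlie a family of stable pointed curves with smooth generic fiber, and let $K_f$ be its relative canonical class. Let $Z\subseteq Y$ be the scheme of nodes, and let $\psi,\psi'$ be the classes of the cotangent lines to the two branches. Then
\[ m!\int_B\ch_{m-1}(f_*\omega_f)=b_m\Big(K_f^m+\int_{[Z]}\sum_{i+j=m-2}(-1)^i\psi^i\psi'^j\Big). \]
\end{thm}

If the fibers of $f$ are semistable of genus at least $2$, then $K_f$ is the pullback of the relative canonical class of the stable model. It is therefore nef by \cite[Theorem 0.4]{Kee99}.

A pair $(Y,\Delta)$ is \emph{toroidal} if it is \'etale locally a normal toric variety with its boundary. Such a pair is log canonical.

\begin{thm}[{\cite[Section 5]{Niz06}, \cite[Theorem 11.3]{Kat94}}]\label{toroidal}
If $(Y,\Delta)$ is toroidal, there is a projective birational morphism $\mu\colon X\to Y$ with $X$ smooth and $R\mu_*\cO_X=\cO_Y$.
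\end{thm}

\section{The geometric genus of abelian covers}

Our aim in this section is to prove the right half of \eqref{two_steps} in general, and its left half in the cases of Theorem \ref{A}.

\subsection{A Clifford inequality over function fields}

Let $K$ be any field, and let $L$ be an extension of degree $\delta<\infty$ of a rational function field $K(t_1,\dots,t_n)$, with $n\geq1$. A \emph{model} is a normal projective integral $K$-scheme with function field $L$. We identify a Cartier divisor on a model with its pullbacks to higher models, and call it \emph{free} if it is globally generated. The space $H^0(M)\subseteq L$ of such a divisor does not depend on the model. Dimensions and intersection numbers are taken over $K$.

Let $H$ be the pullback of the hyperplane at infinity under $(1:t_1:\dots:t_n)$, so that $H$ is free and $H^n=\delta$. Let $C$ be the normal projective curve over $K(t_1,\dots,t_{n-1})$ with function field $L$. It is the generic fiber of $(t_1,\dots,t_{n-1})$ on any sufficiently high model.

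\begin{prop}\label{clifford}
Let $M$ be a free divisor and $\tau\geq1$ an integer. Assume that $\tau H-M$ and $K_C-M|_C$ are linearly equivalent to effective divisors. Then
\[ h^0(M)\leq\frac{M^n}{2\,n!}+n(\tau+1)^{n-1}\delta. \]
\end{prop}

\begin{proof}
Suppose first that $n=1$. The algebraic closure $K_0$ of $K$ in $L$ has degree at most $\delta$. Since $0\leq\deg M\leq\deg K_C$, Clifford's theorem \cite[Theorem 1.6.13]{Sti09}, which is valid over any field of constants, gives $\dim_{K_0}H^0(M)\leq\frac12\deg_{K_0}M+1$. We conclude by multiplying by $[K_0:K]$.

Now let $n\geq2$. Work on a high model $Y$, on which $t_1$ defines a morphism $f\colon Y\to\bP^1_K$. Let $T=f^*(\infty)$, and let $Y_1$ be the generic fiber. Then $Y_1$ is a model of $L$ over $K_1=K(t_1)$. The data attached to $t_2,\dots,t_n$ over $K_1$ are $H|_{Y_1}$, the same degree $\delta$ and the same curve $C$. In particular, $T\cdot H^{n-1}=\delta$.

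For $i\geq0$, set $U_i=H^0(M-iT)$, and let $W_i\subseteq L$ be its $K_1$-span. If $f_*\cO(M)=\bigoplus_j\cO(a_j)$, then $\dim_{K_1}W_i$ is the number of $j$ with $a_j\geq i$. Hence
\[ h^0(M)=\sum_{i=0}^{s}\dim_{K_1}W_i, \]
where $s$ is the largest index with $U_s\neq0$. The class $\tau H-sT$ is effective, and intersecting it with $H^{n-1}$ gives $s\leq\tau$.

For $0\leq i\leq s$, let $N_i$ be the free divisor such that $U_i$ generates $\cO(N_i)$. We have $N_0=M$. Since $U_i+t_1U_i\subseteq U_{i-1}$, we also have $N_i+T\leq N_{i-1}$ for $i\geq1$. Both sides are nef and $T^2=0$, so $N_{i-1}^n\geq N_i^n+nN_i^{n-1}\cdot T$. Summing, we obtain
\[ M^n\geq n\sum_{i=1}^sN_i^{n-1}\cdot T. \]

We have $W_i\subseteq H^0(N_i|_{Y_1})$ and $N_i\leq M$. The induction hypothesis thus gives
\[ \dim_{K_1}W_i\leq\frac{N_i^{n-1}\cdot T}{2\,(n-1)!}+(n-1)(\tau+1)^{n-2}\delta. \]
Consequently,
\[ h^0(M)\leq\frac{M^n}{2\,n!}+\frac{M^{n-1}\cdot T}{2\,(n-1)!}+(n-1)(\tau+1)^{n-1}\delta. \]
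Finally, $M^{n-1}\cdot T\leq\tau^{n-1}\delta$, because $M|_{Y_1}$ and $\tau H|_{Y_1}$ are nef and their difference is an effective class.
\end{proof}

\begin{cor}\label{pg_bound}
Let $X$ be a smooth projective $n$-fold, and let $H$ be a big and globally generated divisor. If $|\tau H-K_X|\neq\emptyset$ for some integer $\tau\geq1$, then
\[ p_g(X)\leq\frac{\vol(K_X)}{2\,n!}+n(\tau+1)^{n-1}H^n. \]
\end{cor}

\begin{proof}
We may assume that $p_g(X)>0$. A general choice of $n+1$ sections of $H$ defines a morphism $(1:t_1:\dots:t_n)\colon X\to\bP^n$ of degree $H^n$. Let $M$ be the moving part of $|K_X|$ on a high model $\mu\colon Y\to X$. Then $h^0(M)=p_g(X)$ and $M^n\leq\vol(K_X)$, and the class $\tau H-M$ is effective.

As $X$ is smooth, we have $M\leq\mu^*K_X\leq K_Y$ as Weil divisors. The curve $C$ lies in the smooth locus of $Y$, since its closed points have codimension one in $Y$. It is the generic fiber of a morphism to a smooth variety, so $K_Y|_C\sim K_C$. Proposition \ref{clifford} therefore applies.
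\end{proof}

\subsection{Passing to covers}

For the rest of this section, $X$ is a smooth projective $n$-fold with generically finite Albanese morphism $a\colon X\to A$, and $g=\dim A$. For $d$ prime to $p$, let $\nu_d\colon X_d\to X$ be the base change of $[d]\colon A\to A$, and let $a_d\colon X_d\to A$ be the other projection. We have
\begin{equation}\label{decomposition}
\nu_{d*}\cO_{X_d}=\bigoplus_{P\in\hat A[d]}a^*P.
\end{equation}
Since $a^*$ is injective on $\Pic^0(A)$, the cover $X_d$ is connected. Set
\[ \gamma(X)=\limsup_{d\to\infty}\ d^{-2g}p_g(X_d). \]
Fix a symmetric very ample divisor $D$ on $A$, and let $H_d=a_d^*D$. This divisor is big and globally generated, and $d^2H_d\sim\nu_d^*H_1$.

\begin{prop}\label{upper}
We have $\gamma(X)\leq\vol(K_X)/(2\,n!)$.
\end{prop}

\begin{proof}
Choose $c\geq1$ with $|cH_1-K_X|\neq\emptyset$, and apply Corollary \ref{pg_bound} to $X_d$, $H_d$ and $\tau=cd^2$. We have $\vol(K_{X_d})=d^{2g}\vol(K_X)$ and $H_d^n=d^{2g-2n}H_1^n$. The error term is thus $O(d^{2g-2})$.
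\end{proof}

\begin{prop}\label{lower_three}
If $n\leq3$, then $\chi(X,\omega_X)\leq\gamma(X)$.
\end{prop}

\begin{proof}
We have $\chi(X_d,\omega_{X_d})=d^{2g}\chi(X,\omega_X)$. If $n\leq2$, the left side is at most $p_g(X_d)+1$, and we are done.

Let $n=3$. Deformations of a line bundle on $X_d$ have tangent space $H^1(\cO_{X_d})$ and obstructions in $H^2(\cO_{X_d})$. By \cite[Chapter 6]{FGA05}, it follows that
\[ \dim\Alb(X_d)=\dim\Pic(X_d)\geq h^1(\cO_{X_d})-h^2(\cO_{X_d}). \]
Hence $\chi(X_d,\omega_{X_d})\leq p_g(X_d)+\dim\Alb(X_d)-1$. It now suffices to prove that $\dim\Alb(X_d)=O(d^{2g-2})$.

Fix a smooth very ample surface $\Sigma\subseteq X$. Its preimage $\Sigma_d$ is smooth and ample, hence connected. By Bertini's irreducibility theorem \cite[Th\'eor\`eme 6.10]{Jou83}, a general member of $|D|$ pulls back on $\Sigma_d$ to a multiple $jC$ of an integral curve $C$. Adjunction gives
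\[ 2p_a(C)-2\leq H_d^2\cdot\Sigma_d+\big|K_{\Sigma_d}\cdot H_d\big|=O(d^{2g-2}). \]

We claim that $C$ generates $\Alb(X_d)$, so that $\dim\Alb(X_d)\leq p_a(C)$. Otherwise, $C$ is contracted by a non-constant morphism from $X_d$ to an abelian variety. The pullback $N$ of an ample divisor is then nef, with $N\cdot\Sigma_d^2>0$ and $N\cdot H_d\cdot\Sigma_d=0$. This is impossible, because $H_d-\varepsilon\Sigma_d$ is $\mathbb Q$-linearly equivalent to an effective divisor for some $\varepsilon>0$.
\end{proof}

\begin{prop}\label{lower_ordinary}
If $A$ is ordinary, then $\chi_{ss}(X,\omega_X)\leq\gamma(X)$.
\end{prop}

\begin{proof}
We first show that $\chi_{ss}(N)\leq\rk N$ for every $V$-module $N$ over $R=k[[x_1,\dots,x_g]]$. We use the induction on $g$ by which Baudin proves that $\chi_{ss}(N)\geq0$. The case $g=0$ is clear.

Let $N'$ be the quotient of $N$ by its $x_g$-power torsion. By Theorem \ref{baudin_V}(1), we have $\chi_{ss}(N)=\chi_{ss}(N')$. As $x_g$ is fixed by $V$ and is a non-zero-divisor on $N'$, there are compatible isomorphisms
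\[ \Tor_i^R(V^{e*}N',k)\cong\Tor_i^{R/x_g}\big(V^{e*}(N'/x_gN'),k\big). \]
Moreover, $N'$ is free at the prime $(x_g)$, so $N'/x_gN'$ has rank $\rk N$ over $R/x_g$. The claim follows by induction.

Apply this to the $V$-module attached to the sheaf $\mathcal G$ of Theorem \ref{baudin_GR}. For general $P\in\Pic^0(A)$, we obtain
\[ \chi_{ss}(X,\omega_X)=\chi_{ss}(A,\mathcal G)\leq h^0(A,\mathcal G\otimes P)\leq h^0(X,\omega_X\otimes a^*P). \]
By semicontinuity, this holds for every $P$. Summing over $\hat A[d]$ and using \eqref{decomposition} gives $d^{2g}\chi_{ss}(X,\omega_X)\leq p_g(X_d)$.
\end{proof}

\section{Varieties with large Euler characteristic}

\subsection{Characteristic two}

\begin{prop}\label{char_two}
Let $p=2$, and let $n\geq2$ be even. There is a smooth projective $n$-fold $X$ of general type and of maximal Albanese dimension with $\vol(K_X)=2^n\chi(X,\omega_X)$.
\end{prop}

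\begin{proof}
Let $A=E^n$, where $E$ is a supersingular elliptic curve. The invariant vector fields $\partial_1,\dots,\partial_n$ of the factors commute and have square zero. Let $L$ be a very ample divisor, with general sections $s_1,\dots,s_n$. They meet transversally in $L^n$ points. Consider
\[ \partial=\sum_i s_i^2\partial_i\colon\ \cO_A(-2L)\longrightarrow T_A. \]
Derivations kill squares, so $\partial^2=0$ in any local trivialization of $L$.

\emph{Step 1: resolving the foliation.} At a zero of $\partial$, the $s_i$ are local coordinates. The quadratic part of $\partial$ is thus a bijective Frobenius-semilinear endomorphism of the tangent space. Such a map has a basis of fixed vectors. In suitable local coordinates $u_i$, we therefore have $\partial u_i\equiv u_i^2$ modulo terms of order three.

Blow up this point. In the chart $u_1=t$, $u_j=tv_j$, the vector field $\partial'=t^{-1}\partial$ satisfies
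\[ \partial' t=t+O(t^2),\qquad \partial'v_j=v_j^2+v_j+O(t). \]
Its zeros on the exceptional divisor are the $2^n-1$ points of $\bP^{n-1}(\mathbb F_2)$, and its linear part at each of them is invertible. We also have $\partial'^2=(t^{-2}\partial t)\,\partial'$, and the function $t^{-2}\partial t$ equals $1$ along $t=0$. The linear part is therefore idempotent, so it is the identity. After blowing up such a point, $\partial'$ becomes the product of an equation of the new exceptional divisor and a vector field with no zero on it.

Perform these blow-ups at all zeros, and call the result $\tilde A$. Let $G$ be the sum of the total transforms of all exceptional divisors. We have blown up $2^nL^n$ points in all. With $D=2L-G$, the field $\partial$ defines a $2$-closed subbundle $\cO(-D)\subseteq T_{\tilde A}$. By \cite{Eke87}, the quotient $\pi\colon\tilde A\to X$ is a flat morphism of degree $2$ onto a smooth projective variety, and
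\[ \pi^*K_X\sim K_{\tilde A}+D\sim2L+(n-2)G. \]
Hence $\vol(K_X)=2^{n-1}L^n$. The Frobenius of $\tilde A$ factors through $X$, so $X$ has maximal Albanese dimension.

\emph{Step 2: the Euler characteristic.} The sheaf $\cM=\pi_*\cO_{\tilde A}/\cO_X$ is invertible. The derivation $\partial$ induces a map $\pi^*\cM\to\cO(D)$, which is an isomorphism because the foliation is a subbundle. The polynomial $r(j)=\chi(X,\cM^j)$ thus satisfies
\[ r(j)+r(j+1)=\chi(\tilde A,jD)=2^nL^n\left(\frac{j^n}{n!}-\binom{j+n-1}{n}\right). \]
This equation has a unique polynomial solution. Write $[z^n]$ for the coefficient of $z^n$ in a power series. Then $j^n/n!=[z^n]e^{jz}$ and $\binom{j+n-1}{n}=[z^n](1-z)^{-j}$, so
\[ r(j)=2^nL^n\cdot[z^n]\left(\frac{e^{jz}}{1+e^z}-\frac{(1-z)^{1-j}}{2-z}\right). \]
The series $1/(1+e^z)-1/2$ is odd, and $[z^n]\frac{1-z}{2-z}=-2^{-n-1}$. As $n$ is even, we obtain $\chi(X,\omega_X)=r(0)=L^n/2$.
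\end{proof}

\subsection{Odd characteristic}

In this subsection, $p$ is odd, $E$ is an elliptic curve and $m\geq2$ is even.

Let $M_r$ be the fiber of $\overline{\cM}_{1,r}\to\overline{\cM}_{1,1}$ over $E$. It is a smooth projective variety with a birational morphism to $E^{r-1}$. It parametrizes stable pointed curves made of $E$ and trees of rational curves. Its boundary components are
\[ \delta_S\cong\overline M_{0,|S|+1}\times M_{r-|S|+1},\qquad S\subseteq\{1,\dots,r\},\quad|S|\geq2. \]
The string equation gives
\begin{equation}\label{string}
\int_{M_r}\psi_i^{r-1}=1\qquad\text{and}\qquad\int_{\overline M_{0,r}}\psi_i^{r-3}=1.
\end{equation}
The universal curve over $M_m$ is $\cC=M_{m+1}$. We denote its sections by $\sigma_1,\dots,\sigma_m$.

Admissible double covers form a proper stack when $p\neq2$ \cite{ACV03}. Together with \cite[Theorem 4.1]{dJ96}, this provides:
\begin{itemize}
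\item an alteration $\rho\colon B\to M_m$ with $B$ smooth and projective, such that the reduced preimage $\Delta_B$ of the boundary has simple normal crossings;
\item an admissible double cover $h\colon Y\to\cC\times_{M_m}B$ branched along the sections.
\end{itemize}
Let $f\colon Y\to B$ be the projection. Marked by the ramification points, it is a family of stable pointed curves of genus $m/2+1$.

We recall the shape of $h$ at the node $uv=t$ corresponding to $\delta_S$, where $t$ is an equation of $\rho^*\delta_S$. If $|S|$ is even, then $h$ is \'etale there. If $|S|$ is odd, then $Y$ is locally $u'v'=t'$, with $u=u'^2$, $v=v'^2$ and $t=t'^2$.

\begin{lem}\label{hodge}
The class $K_f$ is nef, and
\[ K_f^m=(2-m2^{1-m})\deg\rho,\qquad m!\int_B\ch_{m-1}(f_*\omega_f)=(2^m-1)\,b_m\deg\rho. \]
\end{lem}

\begin{proof}
The class $K_f$ is the pullback of $K_{\cC/M_m}+\frac12\sum\sigma_i=\psi_{m+1}-\frac12\sum\sigma_i$. This has non-negative degree on each component of each fiber. The fibers of $f$ are therefore semistable, and $K_f$ is nef.

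The sections are disjoint and $\psi_{m+1}\cdot\sigma_i=0$. By \eqref{string}, we have $\psi_{m+1}^m=1$ and $\sigma_i^m=(-\psi_i)^{m-1}=-1$. Thus $(\psi_{m+1}-\frac12\sum\sigma_i)^m=1-m2^{-m}$, which gives the first formula.

For the second one we use Theorem \ref{mumford}. Again by \eqref{string},
\[ \int_{\delta_S}\sum_{i+j=m-2}(-1)^i\psi^i\psi'^j=(-1)^{|S|}. \]
If $|S|$ is even, the corresponding part of the scheme of nodes of $Y$ is an \'etale double cover of $\rho^*\delta_S$, with the same cotangent lines. It contributes $2\deg\rho$. If $|S|$ is odd, this part is the divisor $\frac12\rho^*\delta_S$, and both $\psi$ and $\psi'$ are halved. It contributes $-2^{1-m}\deg\rho$.

There are $2^{m-1}-1$ subsets of the first kind and $2^{m-1}-m$ of the second. We conclude because
\[ (2-m2^{1-m})+2(2^{m-1}-1)-2^{1-m}(2^{m-1}-m)=2^m-1.\qedhere \]
\end{proof}

\begin{prop}\label{char_odd}
Let $p$ be odd, let $m\equiv2\pmod4$ be positive, and let $n\geq m$. There is a smooth projective $n$-fold $X$ of general type, with a generically finite morphism to an ordinary abelian variety, such that
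\[ \vol(K_X)\leq\frac{2}{(2^m-1)\,b_m}\ n!\,\chi(X,\omega_X). \]
\end{prop}

\begin{proof}
Take $E$ ordinary.

\emph{Step 1: Frobenius base change.} Let $B_q$ be the scheme $B$, with the $k$-structure that makes $F^e\colon B_q\to B$ a $k$-morphism. Let $Y_q\to\cC_q\to B_q$ be the base change of $h$. The variety $Y_q$ is normal and Gorenstein, and $Y_q\to Y$ is finite of degree $q^{m-1}$. Its canonical class is the pullback of $K_f+q^{-1}f^*K_B$. Since $K_f$ is nef and the volume is continuous,
\[ \vol(K_{Y_q})=q^{m-1}\big(K_f^m+o(1)\big). \]
By flat base change and Riemann--Roch, and because $m-1$ is odd,
\[ \chi(\cO_{Y_q})=\chi(\cO_B)-\chi\big(F^{e*}(f_*\omega_f)^\vee\big)=q^{m-1}\Big(\int_B\ch_{m-1}(f_*\omega_f)+o(1)\Big). \]
As $b_m>0$, Lemma \ref{hodge} allows us to fix $q$ such that
\begin{equation}\label{ratio}
0<\frac{\vol(K_{Y_q})}{m!}\leq\frac{2}{(2^m-1)\,b_m}\,\chi(\cO_{Y_q}).
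\end{equation}

\emph{Step 2: adjusting the dimension.} If $n=m$, set $\bar X=Y_q$ and $\ell=1$. Otherwise, let $A'$ be an ordinary abelian variety of dimension $n-m$, with a very ample divisor $L$, and set $\ell=\chi(A',L)$. Let $W\to A'$ be a double cover branched along a smooth member of $|2L|$. Define $\bar X$ as the quotient of $Y_q\times W$ by the product of the two covering involutions. We claim that in both cases
\begin{equation}\label{product}
\frac{\vol(K_{\bar X})}{n!}=\ell\,\frac{\vol(K_{Y_q})}{m!}\qquad\text{and}\qquad(-1)^n\chi(\cO_{\bar X})=\ell\,\chi(\cO_{Y_q}).
\end{equation}

Assume that $n>m$. The quotient map has degree $2$ and is \'etale in codimension one, while $\vol(K_W)=2\,(n-m)!\,\ell$. This gives the first equality. The first direct image of $\cO_{\cC_q}$ on $B_q$ is $H^1(E,\cO_E)\otimes\cO_{B_q}$, so $\chi(\cO_{\cC_q})=0$. Taking invariants in the K\"unneth formula then yields $\chi(\cO_{\bar X})=\chi(\cO_{Y_q})\chi(A',-L)$, which is the second equality.

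\emph{Step 3: resolving $\bar X$.} Let $A'$ be a point if $n=m$. Equip $\cC_q\times A'$ with the boundary formed by the preimages of $\Delta_B$, of the sections and of the branch divisor of $W$. This pair is toroidal, since each node has an equation $uv=t$ with $t$ a unit times a monomial. \'Etale locally, $\bar X$ is either an \'etale cover of it or its normalization in the square root of a monomial. Hence $\bar X$ is toroidal too. Let $X\to\bar X$ be a resolution as in Theorem \ref{toroidal}, so that $\chi(X,\omega_X)=(-1)^n\chi(\cO_{\bar X})$.

The pullback to $\bar X$ of the reduced boundary of $B_q$ is a reduced Cartier divisor $D$ contained in the toroidal boundary. Thus $(\bar X,D)$ is log canonical, and $\bar X$ has non-negative discrepancies at all divisors centered in $D$. Outside $D$, it has at worst transversal $A_1$ singularities. So $\bar X$ is canonical, and $\vol(K_X)=\vol(K_{\bar X})$.

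By \eqref{ratio} and \eqref{product}, $X$ is of general type and satisfies the required inequality. Finally, $X\to\cC\times A'\to E^m\times A'$ is generically finite.
\end{proof}

\section{Chern numbers of subvarieties of abelian varieties}

By a \emph{Chern polynomial of degree $n$} we mean a real polynomial in $c_1,c_2,\dots$ which is homogeneous of degree $n$, where $\deg c_i=i$.

\begin{thm}\label{realization}
Let $Q$ be a non-zero globally generated vector bundle on a smooth projective variety $S$ of dimension $n\geq1$. Let $A$ be an abelian variety of dimension greater than $2n$. For each power $q$ of $p$, there are a smooth $n$-fold $X_q\subseteq A$ with ample canonical bundle and a number $\lambda_q>0$, such that
\[ \lim_{q\to\infty}\frac1{\lambda_q}\int_{X_q}P(\Omega_{X_q})=\int_SP(Q) \]
for every Chern polynomial $P$ of degree $n$.
\end{thm}

\begin{proof}
Choose an exact sequence $0\to\mathcal R\to\cO_S^g\to Q\to0$. Fix a very ample divisor $M$ on $A$, and a very ample divisor $H$ on $S$ such that $\mathcal R(H)$ is globally generated and $K_S+H$ is ample. None of these depends on $q$.

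\emph{Step 1: a quotient.} The group $\mathbb G_a^g$ acts on $\bP^g$ by translations of $\mathbb A^g$, and hence diagonally on $W=(\bP^g)^{n+1}$. Write $[y_l:x_l]$ for the coordinates of the $l$-th factor, with $x_l$ a vector of length $g$. Let $T=W\times S\times A$, and let $T^\circ$ be the union of the charts $\{y_l\neq0\}$. Its complement has codimension $n+1$. On the $l$-th chart, set $u_l=x_l/y_l$. Translating the other factors by $-u_l$ identifies this chart with $\mathbb A^g\times(\bP^g)^n\times S\times A$, where the group acts on the first factor only.

Let $\mathbb V\subseteq\mathbb G_a^g\times S$ be the total space of $Q^\vee$. Let $\Gamma=\alpha_q^g$ and $G=\mathbb V\cap(\Gamma\times S)$. Then $G$ is finite and flat of order $q^{\rk Q}$ over $S$, and $\mathbb V/G$ is the total space of $F^{e*}Q^\vee$. Let $\pi\colon T^\circ\to Y=T^\circ/G$ be the quotient.

Locally on $S$, make a linear change of coordinates $u_l=(v',v'')$ such that $\mathbb V=\{v''=0\}$. Then $\pi$ replaces $(v',v'')$ by $(v'^q,v'')$. In particular, $Y$ is smooth. The kernel of $d\pi$ is spanned by the infinitesimal action of $\mathbb V$, and its cokernel by that of $\mathbb V/G$. This gives an exact sequence
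\begin{equation}\label{tangent}
0\to Q^\vee\to T_{T^\circ}\to\pi^*T_Y\to F^{e*}Q^\vee\to0.
\end{equation}

\emph{Step 2: a linear system.} We now separate points and tangent vectors of $Y$ by a line bundle whose component along $S$ is independent of $q$. The quotient $\bar W=W/\Gamma$ is finite over the Frobenius twist $W^{(q)}$. Pulling back $\cO(1,\dots,1)$ gives an ample and globally generated divisor $\theta$ on $\bar W$, which becomes $\cO(q,\dots,q)$ on $W$. Let $r\colon Y\to\bar W\times S\times A$ be the natural map.

Let $\Lambda_1\subseteq H^0(Y,r^*(\theta+H))$ be spanned by the pullbacks of all sections of $\theta+H$, together with the sections
\[ \langle\beta,u_l\rangle\,w. \]
Here $\beta\in H^0(S,\mathcal R(H))\subseteq H^0(S,H)^g$, and $w$ is the product of $y_l^q$ with the $q$-th power of one coordinate from each other factor of $W$. These expressions are regular on $T$. They are $G$-invariant because $\mathcal R$ annihilates $\mathbb V$. The forms $\langle\beta,u_l\rangle$ span the coordinates $v''$ over $\cO_S$, and these generate $\cO_Y$ as an algebra over the target of $r$. Hence $\Lambda_1$ embeds every fiber of $r$.

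Choose $j\geq1$ such that $j\theta$ is very ample, and let $\Lambda$ be the product of $\Lambda_1$ with $H^0(j\theta+H+M)$. Then $\Lambda$ separates all subschemes of length two of $Y$. It pulls back to a base point free system on all of $T$, in the ample class
\[ \xi=\sum_l\eta_l+2H+M. \]
Here $\eta_l$ denotes $q(j+1)$ times the hyperplane class of the $l$-th factor of $W$.

\emph{Step 3: the subvariety.} Let $c=\dim W+\dim A$. Take $c$ general members of $\Lambda$, with intersections $\tilde X\subseteq T$ and $X_q\subseteq Y$. As $T\setminus T^\circ$ has dimension $c-1$, it does not meet $\tilde X$. Thus $\tilde X=\pi^{-1}(X_q)$, and $X_q$ is proper. By Bertini's theorems \cite[Th\'eor\`eme 6.10]{Jou83}, it is smooth and irreducible of dimension $n$.

The subschemes of length two contained in a fiber of $Y\to A$ form a family of dimension $2\dim Y-\dim A=2c+2n-\dim A<2c$. Containing one of them imposes $2c$ conditions on our sections. Therefore $X_q$ contains none, and $X_q\to A$ is a closed immersion.

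\emph{Step 4: Chern numbers.} By \eqref{tangent}, we have in $K_0(\tilde X)$
\[ \pi^*\Omega_{X_q}=F^{e*}Q-Q+\Omega_T-c\,\cO(-\xi). \]
In particular, $\pi^*K_{X_q}=(q-1)c_1(Q)+K_T+c\xi$ is ample.

Since $c_i(F^{e*}Q)=q^ic_i(Q)$, the difference $P(\pi^*\Omega_{X_q})-q^nP(Q)$ is a polynomial in the $\eta_l$, in $M$ and in finitely many fixed classes on $S$. Its coefficients are $O(q^{n-1})$, uniformly in $j$. The integral over $T$ of any monomial in these classes is $(q(j+1))^{\dim W}$ times a constant. As $\tilde X$ has class $\xi^c$ and degree $q^{\rk Q}$ over $X_q$, we obtain
\[ \int_{X_q}P(\Omega_{X_q})=\lambda_q\Big(\int_SP(Q)+O(q^{-1})\Big),\qquad\lambda_q=q^{n-\rk Q}\int_{W\times A}\Big(\sum_l\eta_l+M\Big)^c.\qedhere \]
\end{proof}

\section{Proof of the main results}

\begin{thm}\label{main_positive}
Let $X$ be a smooth projective $n$-fold of maximal Albanese dimension. If $n\leq3$, or if $X$ is weakly ordinary, then $\vol(K_X)\geq2\,n!\,\chi(X,\omega_X)$.
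\end{thm}

\begin{proof}
By Proposition \ref{upper}, it suffices to show that $\chi(X,\omega_X)\leq\gamma(X)$. For $n\leq3$, this is Proposition \ref{lower_three}. In the weakly ordinary case, combine Theorem \ref{baudin_GR}(2) with Proposition \ref{lower_ordinary}.
\end{proof}

\begin{thm}\label{main_negative}
Assume that $n\geq6$, or that $n\geq4$ and $p=2$. There is a smooth projective $n$-fold $X$ of general type and of maximal Albanese dimension with
\[ \vol(K_X)\leq\min\left\{\tfrac43\,n!,\ 2n^3\pi^n\right\}\cdot\chi(X,\omega_X). \]
\end{thm}

\begin{proof}
Suppose that $p=2$. For even $n$, Proposition \ref{char_two} gives $\vol(K_X)/\chi(X,\omega_X)=2^n$. For odd $n$, take the product of the example of dimension $n-1$ with a curve of genus two. The ratio is then $n2^n$. Both bounds follow, since $2^n\leq\frac23n!$ for $n\geq4$.

Suppose that $p$ is odd. Apply Proposition \ref{char_odd} with the largest $m\leq n$ such that $m\equiv2\pmod4$. Then $m\geq6$, so $(2^m-1)b_m\geq63/42=3/2$. This gives the first bound. Since $m\geq n-3$, we also have
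\[ \frac{2\,n!}{(2^m-1)\,b_m}\leq\frac{n!}{m!}\cdot\frac{(2\pi)^m}{2^m-1}\leq2n^3\pi^n.\qedhere \]
\end{proof}

\begin{thm}\label{main_chern}
Let $A$ be an abelian variety of dimension greater than $2n$, where $n\geq1$.
\begin{enumerate}
\item A Chern polynomial $P$ of degree $n$ satisfies $\int_XP(\Omega_X)\geq0$ for all smooth $n$-folds $X\subseteq A$ if and only if its coefficients in the basis of Schur polynomials are non-negative.
\item If $n\geq14$ and $n\equiv2\pmod4$, there is a smooth $n$-fold $X\subseteq A$ with $K_X$ ample and $K_X^n<n!\,\chi(X,\omega_X)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The bundle $\Omega_X$ is globally generated, so its Schur numbers are non-negative \cite[Example 12.1.7]{Ful98}. Conversely, fix a partition $\mu$ of $n$. A large Grassmannian contains a Schubert variety of dimension $n$ on which the Schur class $s_\mu$ of the universal quotient bundle has degree $1$, while the other Schur classes of degree $n$ have degree $0$. Let $S$ be a smooth projective alteration of it, and let $Q$ be the pullback of the quotient bundle. Then $\int_SP(Q)$ is a positive multiple of the coefficient of $s_\mu$ in $P$. It is non-negative by Theorem \ref{realization}.

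(2) By Serre duality and Riemann--Roch, $\chi(X,\omega_X)=\int_X\mathrm{td}_n(\Omega_X)$. Apply Theorem \ref{realization} to $S=\bP^n$ and $Q=\cO(1)$. We obtain
\[ \lim_{q\to\infty}\frac{n!\,\chi(X_q,\omega_{X_q})}{K_{X_q}^n}=b_n\geq\frac76, \]
so $X=X_q$ has the required property for $q\gg0$.
\end{proof}

\end{document}
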